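# Parabolic Itô equations with $C^{1,1}$ diffusion generate random dynamical systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Gao, Garrido-Atienza and Schmalfuß proved that $du=(Au+F(u))dt+G(u)dB^H$ generates a random dynamical system when $H>1/2$ and $G$ has two bounded derivatives. We prove this at the endpoint $H=1/2$ under weaker hypotheses on the coefficients. We need only that the semigroup is analytic, that $F$ is Lipschitz on bounded sets with linear growth, and that $DG$ is bounded and Lipschitz on the state space. No boundedness, smoothing or compatibility with $A$ is required of $G$. Counterexamples show that the range $H\ge 1/2$ and the regularity $C^{1,1}$ are optimal, and that analyticity cannot be dropped.

## 1. Background and results

Let $U,V$ be real separable Hilbert spaces, and let $\mathcal H=L_2(U,V)$ be the space of Hilbert–Schmidt operators. Let $\mathbb P$ be the law on $\Omega=C_0(\mathbb R;U)$ of a two-sided Wiener process $W$ with trace-class covariance $Q$. Put $\theta_a\omega=\omega(a+\cdot)-\omega(a)$. We study the Itô equation
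$$du=(Au+F(u))\,dt+G(u)\,dW\tag{1}$$
under the following hypotheses.

* **(A)** $A$ generates an analytic $C_0$-semigroup $S$ on $V$.
* **(F)** $F:V\to V$ is Lipschitz on bounded sets and has linear growth.
* **(G)** $G:V\to\mathcal H$ is Fréchet differentiable, and $DG$ is bounded and Lipschitz.

For each initial value, (1) has a unique continuous mild solution, with all moments locally bounded in time [DZ]. Its exceptional set depends on the initial value. Since $V$ is infinite-dimensional, Kolmogorov's criterion cannot remove this dependence.

### Known results

The main theorem of [CGGS] gives unique pathwise solutions and a continuous, compact random dynamical system when $W$ is replaced by a trace-class fractional Brownian motion with $H>1/2$. There $-A$ is strictly positive and self-adjoint with compact inverse, $F$ is Lipschitz, and $G$ is $C^2$ with bounded first and second derivatives. The authors describe the Brownian case as largely unsolved.

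The later general results that reach $H=1/2$ impose more on $G$.

* Garrido-Atienza, Lu and Schmalfuß [GLS] treat $H\in(1/3,1/2]$. They require $G$ to be bounded, with three bounded derivatives, and to take values in $L_2(V,\hat V)$, where the embedding $\hat V\subset V$ is Hilbert–Schmidt. Hesse and Neamţu [HN1] also use a bounded, smoothing $C^3$ coefficient.
* The controlled rough path theory of [GH, GHN, HN2] allows $G$ to lose spatial regularity. It requires $G$ to be $C^3$ on several spaces of a scale attached to $A$. The global result [HN2] also assumes that $DG\cdot G$ has bounded derivative. For mild rough solutions with $H>1/4$, see [VF].
* For linear noise, see [MZZ, GP]. Esquivel and Weber [EW] recently constructed a flow for the Allen–Cahn equation with space-time white noise and a $C_b^5$ Nemytskii coefficient.

To my knowledge, the existence of a flow under conditions on the state space alone was open even for $G\in C_b^\infty(V;\mathcal H)$.

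### New results

As in [CGGS], $C^{\gamma,\sim}([0,T];V)$ is the space of continuous paths with finite norm
$$\sup_t|u_t|+\sup_{0<s<t\le T}s^\gamma\frac{|u_t-u_s|}{(t-s)^\gamma}.$$

**Theorem 1.** *Assume (A), (F), (G). There is a Borel map $\varphi:\mathbb R_+\times\Omega\times V\to V$ with the following properties, of which (ii)–(v) hold for every $\omega$.*

*(i) For each $x$, $\varphi(\cdot,\cdot,x)$ is indistinguishable from the Itô solution starting at $x$. Outside one null set, and for all $x$ simultaneously, $\varphi(\cdot,\omega,x)$ is the unique pathwise solution starting at $x$, in the sense of Definition 4.*

*(ii) The map $\varphi$ is continuous in $(t,x)$, $\varphi(0,\omega,x)=x$, and $\varphi(t+s,\omega,x)=\varphi(t,\theta_s\omega,\varphi(s,\omega,x))$.*

*(iii) There is a deterministic $c$ such that*
$$\sup_{t\le T}|\varphi(t,\omega,x)|\le C(\omega,T)(1+|x|)^{\exp(cT)}.$$
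*On each ball, the map $x\mapsto\varphi(\cdot,\omega,x)\in C([0,T];V)$ is Hölder continuous, with exponent depending on $\omega$, $T$ and the ball.*

*(iv) The path $\varphi(\cdot,\omega,x)$ lies in $C^{\gamma,\sim}([0,T];V)$ for all $\gamma<1/2$. If $S(t)$ is compact for all $t>0$, then so is $\varphi(t,\omega,\cdot)$.*

*(v) If, in addition, $F$ and $DG$ have bounded Lipschitz derivatives, then $\varphi(t,\omega,\cdot)$ is continuously Fréchet differentiable.*

The Stratonovich equation is covered too. Indeed, if $Qe_i=q_ie_i$, the correction $\frac12\sum_iq_iDG(x)[G(x)e_i]e_i$ satisfies (F).

**Theorem 2 (sharpness).** *In (a) and (b), $-A$ is strictly positive and self-adjoint with compact inverse, and $F$ is continuous and affine.*

*(a) For each $H\in(0,1/2)$ there are $A$, $F$ and a continuous affine $G$, with $U=\mathbb R$, having the following property. For almost every fractional Brownian path $\omega$ of index $H$, and every sequence of $C^1$ paths $\omega^j\to\omega$ uniformly on $[0,1]$, the solutions $u^j$ driven by $\omega^j$ and starting at $0$ satisfy $|u^j_1|\to\infty$.*

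*(b) For each $\alpha\in(0,1)$ there are $A$, $F$ and a bounded $G$ with bounded $\alpha$-Hölder derivative, with $U=\mathbb R^4$, such that the solution of (1) at time $1$ has no version that is continuous in the initial value.*

*(c) The conclusion of (b) also holds for some skew-adjoint $A$ and bounded linear $G$, with $F=0$ and $U=\mathbb R$.*

Thus, for the class of coefficients in [CGGS], the exact range for solutions without renormalisation is $H\ge1/2$. Theorem 1 does not cover cylindrical noise or coefficients that lose spatial regularity. Theorem 2.3 in the arXiv version of [GP] asserts a linear flow for every $C_0$-semigroup; part (c) shows that some restriction on the semigroup is needed there.

**Method.** We use a Davie-type notion of solution [Da] and the semigroup-twisted iterated integrals of Gubinelli and Tindel [GT]. A representation of $S$ by step functions bounds these integrals uniformly over all coefficients. Each dyadic scale then contributes an amount of order $h$ to an increment over a time $h$. This reflects the Besov regularity of Brownian motion, whose use in rough analysis is developed in [FS]. Only logarithmically many scales matter, so an Osgood argument gives both non-explosion and continuous dependence. A model for working at the critical regularity is Davie's endpoint uniqueness theorem [Da].

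**Notation.** Fix $M\ge1$ with $\|S(t)\|,\|tAS(t)\|\le M$ for $0<t\le2$. Unless stated otherwise, $C$ depends only on $M$, $\operatorname{tr}Q$, $\|G(0)\|$, the bounds in (G), and the growth constant of $F$. A *dyadic interval* is an interval $[j2^{-n},(j+1)2^{-n}]$ with $j\in\mathbb Z$, $n\ge0$. We write $\mathcal D_k(I)$ for the partition of $I$ into $2^k$ equal intervals.

## 2. The noise and pathwise solutions

For $0<h\le1$ define the seminorm
$$[y]_h=|(S(h)-1)y|+\sup_{0<\sigma\le h}|\sigma AS(\sigma)y|.$$
The bounds on $S$ give, for $0\le a\le1$,
$$[S(a)y]_h\le M[y]_h,\qquad [S(a)y]_h\le \frac{Ch}{a+h}|y|.\tag{2}$$
For $J=[s,t]$, $g\in\mathcal H$, $y\in V$ and $B\in L(V,\mathcal H)$, consider the Itô integrals
$$X_Jg=\int_s^tS(t-r)g\,dW_r,$$
$$\mathbb X_J(B;y,g)=\int_s^tS(t-r)B\big[(S(r-s)-1)y+X_{[s,r]}g\big]dW_r.$$

**Lemma 3.** *For dyadic $J$ there are versions of these integrals and random variables $w(J)\ge|J|^{1/2}$ such that the following hold on a set $\Omega_0$ of full measure, for all $B,y,g$ simultaneously.*

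*(a) The map $X_J$ is linear, $\mathbb X_J$ is linear in $B$ and in the pair $(y,g)$, and*
$$|X_Jg|\le w(J)\|g\|,\qquad |\mathbb X_J(B;y,g)|\le\|B\|\big(w(J)[y]_{|J|}+w(J)^2\|g\|\big).$$

*(b) Let $J,J'$ be the left and right halves of a dyadic interval $\hat J$. Put $h=|J|$ and $y'=S(h)y+X_Jg$. Then $w(J)=w(J')$ and*
$$X_{\hat J}g=S(h)X_Jg+X_{J'}g,$$
$$\mathbb X_{\hat J}(B;y,g)=S(h)\mathbb X_J(B;y,g)+X_{J'}(B[y'-y])+\mathbb X_{J'}(B;y',g).$$

*(c) For all $N\in\mathbb N$ and $\gamma\in[1/4,1/2)$ there is a finite $K=K(\omega,N,\gamma)\ge1$ such that, for every dyadic $I\subset[-N,N]$ and every finite $\mathcal K\subset\mathbb N_0$,*
$$w(I)\le K|I|^\gamma,\qquad \sum_{k\in\mathcal K}\sum_{J\in\mathcal D_k(I)}w(J)^2\le C\,\#\mathcal K\,|I|+K|I|^\gamma.$$

*These versions also agree almost surely with the Itô integrals when $B,y,g$ are strongly measurable with respect to the past at time $s$, with $B$ bounded and $y,g$ square integrable.*

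*Proof.* Let $h=t-s$. On $(0,h]$ put $\nu=\delta_h+\mathbf 1_{(0,h)}\,d\tau/\tau$. Set $T(\tau)=\tilde T(\tau)=-\tau AS(\tau)$ for $\tau<h$, and $T(h)=S(h)$, $\tilde T(h)=S(h)-1$. For $0<a\le h$,
$$S(a)=\int\mathbf 1_{a\le\tau}T(\tau)\,\nu(d\tau),\qquad S(a)-1=\int\mathbf 1_{a\le\tau}\tilde T(\tau)\,\nu(d\tau).\tag{3}$$
Moreover, $\|T(\tau)\|\le M$ and $|\tilde T(\tau)y|\le[y]_h$.

Take jointly measurable versions, depending only on the increments of $W$ in $J$, of
$$\xi_1(\tau)=W_t-W_{t-\tau},\qquad \xi_2(\tau,\sigma)=\int_s^t\mathbf 1_{t-\tau\le r\le s+\sigma}\,dW_r,$$
$$\xi_3(\tau,\sigma)=\int_{t-\tau}^t(W_r-W_{s\vee(r-\sigma)})\otimes dW_r.$$
The last variable takes values in the Hilbert tensor product $U\otimes U$. By the Burkholder–Davis–Gundy inequality, their $L^p$ norms, for $p\ge2$, are at most
$$C_p\tau^{1/2},\qquad C_p(\tau\sigma)^{1/4},\qquad C_p(\tau\sigma)^{1/2},\tag{4}$$
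respectively.

Define $\mathcal L_{\tau\sigma}:U\otimes U\to V$ by $\mathcal L_{\tau\sigma}(e\otimes f)=T(\tau)B[T(\sigma)ge]f$. Its Hilbert–Schmidt norm is at most $M^2\|B\|\|g\|$. We take as our versions the Bochner integrals
$$X_Jg=\int T(\tau)g\,\xi_1(\tau)\,\nu(d\tau),$$
$$\mathbb X_J(B;y,g)=\iint\Big(T(\tau)B[\tilde T(\sigma)y]\,\xi_2(\tau,\sigma)+\mathcal L_{\tau\sigma}\xi_3(\tau,\sigma)\Big)\nu(d\tau)\nu(d\sigma).$$

The stochastic Fubini theorem [DZ] allows an Itô integral to be exchanged with a parameter integral whenever the $L^2(\Omega\times J)$ norm of the integrand is integrable in the parameter. Here these norms obey the bounds (4), which are integrable against $\nu$ or $\nu\otimes\nu$. By (3), our formulas therefore give the Itô integrals. This includes the random coefficients in the last assertion of the lemma.

Put
$$w_0(J)=h^{1/2}+M\int|\xi_1|\,d\nu+M\iint|\xi_2|\,d\nu\,d\nu+M\Big(\iint|\xi_3|\,d\nu\,d\nu\Big)^{1/2}.$$
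Let $w(J)=w_0(J)+w_0(J^*)$, where $J^*$ is the dyadic sibling of $J$. Then (a) holds, and (4) gives $\|w(J)\|_{L^p}\le C_p|J|^{1/2}$.

For fixed $B,y,g$, the identities in (b) hold almost surely, by splitting the Itô integrals at the midpoint. Both sides are continuous in $(y,g)$. By dominated convergence, they are also continuous under bounded strong convergence of $B$. Every $B$ is a bounded strong limit of operators with finite rational matrices in fixed orthonormal bases. Hence one null set suffices for (b).

For (c), note that the variables $w(J)$ of one generation are independent, apart from the equalities between siblings. Therefore
$$\Theta(I)=\sum_{k\ge0}\Big|\sum_{J\in\mathcal D_k(I)}\big(w(J)^2-\mathbb Ew(J)^2\big)\Big|$$
satisfies $\|\Theta(I)\|_{L^2}\le C\sum_k2^{-k/2}|I|\le C|I|$. If $p(1/2-\gamma)>1$, then
$$\mathbb E\sum_{I\subset[-N,N]\text{ dyadic}}\Big(\big(|I|^{-\gamma}w(I)\big)^p+\big(|I|^{-\gamma}\Theta(I)\big)^2\Big)<\infty.$$
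Since $\mathbb Ew(J)^2\le C|J|$, this proves (c). It suffices to use rational $\gamma$. ∎

For a continuous path $u$ and a dyadic interval $J=[s,t]$ in its domain, put
$$Z_u(J)=u_t-S(t-s)u_s,\qquad E_u(J)=Z_u(J)-X_JG(u_s),$$
$$\rho_u(J)=E_u(J)-\mathbb X_J\big(DG(u_s);u_s,G(u_s)\big)-\int_s^tS(t-r)F(u_r)\,dr.$$

**Definition 4.** Let $\omega\in\Omega_0$. A continuous path $u$ is a *pathwise solution* if, for every dyadic interval $I$ in its domain,
$$\liminf_{k\to\infty}\sum_{J\in\mathcal D_k(I)}|\rho_u(J)|=0.$$

No adaptedness or Hölder regularity is assumed. Restrictions of pathwise solutions are pathwise solutions.

**Lemma 5.** *For each $a\in\mathbb R$ and $x\in V$, the Itô solution $u$ with $u_a=x$ is almost surely a pathwise solution.*

*Proof.* Work on a bounded time interval, and let constants depend on it and on $x$. For dyadic $J=[s,t]$ of length $h$, put $\mu=h^{1/2}+h/(t-a)$.

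For $r\in J$ and $a\le q\le s$, we have $\|(S(r-s)-1)S(s-q)\|\le Ch/(t-q)$. The mild equation and the moment bounds therefore give $\|u_r-u_s\|_{L^4}\le C\mu$.

Put $p_r=(S(r-s)-1)u_s+X_{[s,r]}G(u_s)$. Then
$$u_r-u_s-p_r=\int_s^rS(r-q)F(u_q)\,dq+\int_s^rS(r-q)\big(G(u_q)-G(u_s)\big)dW_q$$
has $L^2$ norm at most $C\mu^2$. By Lemma 3,
$$\rho_u(J)=\int_s^tS(t-r)\big(G(u_r)-G(u_s)-DG(u_s)p_r\big)dW_r.$$
Taylor's formula gives $\|\rho_u(J)\|_{L^2}\le Ch^{1/2}\mu^2$. The sum of $\mu^2$ over $J\in\mathcal D_k(I)$ is bounded independently of $k$. Hence the sums in Definition 4 tend to zero in $L^1$, and Fatou's lemma finishes the proof. ∎

## 3. Two logarithmic estimates

This section is deterministic. Fix $\omega\in\Omega_0$ and $N,\gamma,K$ as in Lemma 3. Let $I=[a,b]\subset[-N,N]$ be dyadic, with
$$\kappa:=K|I|^\gamma\le1.$$
Write $\mathcal D_k=\mathcal D_k(I)$, and let $\|\cdot\|_{p,k}$ be the $\ell^p$ norm over $\mathcal D_k$. Put $\Lambda_m=(m+1)|I|+\kappa$. Lemma 3(c) gives
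$$\|w\|_{\infty,k}\le\kappa2^{-k/4},\qquad \|w\|_{2,k}\le C,\qquad \sum_{k\le m}\|w\|_{2,k}^2\le C\Lambda_m.\tag{5}$$

For a path $f$ on $I$ and $J=[s,t]\in\mathcal D_k$, put
$$o_f(J)=|Z_f(J)|+[f_s]_{|J|},\qquad \ell(J)=\frac{|J|}{t-a}.$$
Then $\|\ell\|_{1,k}\le k+1$ and $\|\ell\|_{2,k}\le2$. By (2),
$$|f_t-f_s|+[f_t]_{|J|}\le Co_f(J),\qquad o_f(J)\le C\sup_I|f|.\tag{6}$$
For a nonnegative function $z$ of dyadic intervals, define
$$Pz(J)=\sum_{j=0}^k2^{j-k}\sum_{\substack{J'\in\mathcal D_j\\ \operatorname{dist}(J,J')\le3|J'|}}z(J').$$

The next lemma replaces any assumption on $G$ in spaces other than $V$.

**Lemma 6.** *We have $o_f\le C(|f_a|\,\ell+P|Z_f|)$, and*
$$\|Pz\|_{1,k}\le C\sum_{j\le k}\|z\|_{1,j},\qquad \|Pz\|_{2,k}\le C\sum_{j\le k}2^{-(k-j)/2}\|z\|_{2,j}.$$
*In particular, $\|Pw\|_{2,k}\le C$ and $\sum_{k\le m}\|Pw\|_{2,k}^2\le C\Lambda_m$.*

*Proof.* Fix $J=[s,t]\in\mathcal D_k$. Call $J'=[s',t']\in\bigcup_{j\le k}\mathcal D_j$ admissible if $J'\subset[a,s]$ and $|J'|\le t-t'$. Every member of $\mathcal D_k$ contained in $[a,s]$ is admissible. So the maximal admissible intervals tile $[a,s]$.

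The parent of a maximal admissible $J'$ either extends beyond $s$, or ends less than $2|J'|$ before $t$. In both cases $s-t'\le3|J'|$. Telescoping over the maximal intervals gives
$$f_s=S(s-a)f_a+\sum_{J'}S(s-t')Z_f(J').$$
Apply (2) and use $|J|/(t-t')\le|J|/|J'|$. This proves the first assertion.

For fixed $j$, each $J$ involves at most nine intervals $J'\in\mathcal D_j$, and each $J'$ is involved in at most $9\cdot2^{k-j}$ intervals $J$. This gives the two norm bounds. The bounds on $Pw$ follow from (5) and Young's convolution inequality. ∎

We first bound the very small scales, allowing a polynomial loss in the size of the solution.

**Lemma 7.** *There is a constant $c_0\in(0,1]$ with the following property. Let $u$ be a pathwise solution on $I$ with $2+|u|\le R$, and suppose $\kappa\le c_0$. Then*
$$\|\rho_u\|_{1,m}\le CR^6\kappa\,2^{-m/5}\qquad\text{whenever }2^m\ge R^4.\tag{7}$$

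*Proof.* By Lemma 3(a) and $|J|\le w(J)^2$,
$$|E_u|\le|\rho_u|+C(w\,o_u+Rw^2).\tag{8}$$

Suppose first that $R\kappa\le c_0$. Let $\hat J\subset I$ be dyadic, with halves $J=[s,q]$ and $J'=[q,t]$. Write $G_r=G(u_r)$, $B_r=DG(u_r)$ and $y=u_q-E_u(J)$. By Lemma 3(b),
$$\rho_u(\hat J)=S(t-q)\rho_u(J)+\rho_u(J')+\Gamma(\hat J),\tag{9}$$
where
$$\begin{aligned}\Gamma(\hat J)={}&X_{J'}\big(G_q-G_s-B_s[y-u_s]\big)+\mathbb X_{J'}(B_q-B_s;u_q,G_q)\\&+\mathbb X_{J'}(B_s;u_q-y,G_q-G_s).\end{aligned}$$
Taylor's formula, (6) and (8) give
$$|\Gamma(\hat J)|\le Cw\big(o_u^2+|E_u|+Rw\,o_u\big)\le Cw\big(o_u^2+R^2w^2+|\rho_u|\big),\tag{10}$$
with the right sides evaluated at $J$.

Since $o_u\le CR$ and $w\le1$, (8) yields $|Z_u|\le CRw+|\rho_u|$. Lemma 6 then gives $o_u\le CR(\ell+Pw)+CP|\rho_u|$. Distinguishing which of these two terms is larger, and using $o_u\le CR$ again, we get
$$o_u^2\le CR^2(\ell+Pw)^2+CR\,P|\rho_u|.$$

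Let $e_k=\|\rho_u\|_{1,k}$ and $e_n^*=\max_{k\le n}e_k$. By (5), (10) and Lemma 6, for $1\le j\le n$,
$$\|\Gamma\|_{1,j-1}\le C\kappa2^{-j/4}\big(R^2+R(j+1)e_n^*\big).$$
Iterate (9) from level $k$ to level $n$ before taking norms. Each product of semigroup operators is a single operator of norm at most $M$. Hence
$$e_k\le Me_n+C\kappa2^{-k/5}(R^2+Re_n^*),\qquad k\le n.$$
If $c_0$ is small enough, this implies $e_n^*\le2Me_n+R$. Let $n\to\infty$ along a sequence with $e_n\to0$. We obtain
$$e_k\le CR^2\kappa2^{-k/5}\qquad(k\ge0).\tag{11}$$

Now assume only $\kappa\le c_0$. Let $j$ be the least integer with $2^j\ge R^4$. Each $I'\in\mathcal D_j$ satisfies $K|I'|^\gamma\le\kappa2^{-j/4}\le c_0/R$, so (11) applies on $I'$. For $m\ge j$, summing over $I'$ gives
$$e_m\le C2^jR^2\kappa2^{-j/4}2^{-(m-j)/5}.$$
Since $2^j\le2R^4$, this proves (7). ∎

Let $L_R$ be $R$ plus the Lipschitz constant of $F$ on the ball of radius $R$.

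**Proposition 8.** *There are constants $c_1\in(0,c_0]$ and $C_1\ge1$ with the following property. Let $u,\bar u$ be pathwise solutions on any interval $[s,t]\subset[-N,N]$. Put $h=t-s$ and $v=u-\bar u$. Suppose $Kh^\gamma\le c_1$ and, on $[s,t]$,*
$$2+|u|\le R,\qquad 2+|\bar u|\le R,\qquad |v|\le\varepsilon,$$
*where $0<\varepsilon\le1$. Then*
$$|u_t-S(h)u_s|\le C_1R\,(h\log R+Kh^\gamma),\tag{12}$$
$$|v_t-S(h)v_s|\le C_1L_R\,\varepsilon\,\big(h\log(R/\varepsilon)+Kh^\gamma\big).\tag{13}$$

*Proof.* First let $[s,t]=I$ be dyadic. Take $m=\lceil30\log_2(R/\varepsilon)\rceil$ and $\Lambda=\Lambda_m$. By Lemma 7,
$$\|\rho_u\|_{1,m}+\|\rho_{\bar u}\|_{1,m}\le C\kappa\varepsilon,\qquad \Lambda\le C\big(h\log(R/\varepsilon)+\kappa\big).\tag{14}$$

Define $E_v:=E_u-E_{\bar u}$. Put $d_u=d_{\bar u}=R$ and $d_v=\varepsilon$. For $f\in\{u,\bar u,v\}$, we have
$$|Z_f|\le Cd_fw+|E_f|.\tag{15}$$
Set
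$$Y_f=\sum_{k\le m}\|w\,o_f\|_{1,k},\qquad E_f^*=\max_{k\le m}\|E_f\|_{1,k}.$$
Lemma 6, (5) and the Cauchy–Schwarz inequality give
$$\begin{aligned}Y_f&\le C\sum_{k\le m}\Big(d_f\|w\|_{2,k}\|Pw\|_{2,k}+\kappa2^{-k/4}(k+1)(d_f+E_f^*)\Big)\\&\le C(d_f\Lambda+\kappa E_f^*).\end{aligned}\tag{16}$$

Let $g$ be $G(u)$, $G(\bar u)$ or $G(u)-G(\bar u)$, according as $f$ is $u$, $\bar u$ or $v$. If $\hat J$ has left half $J=[p,q]$ and right half $J'$, then
$$E_f(\hat J)=S(|J|)E_f(J)+E_f(J')+X_{J'}(g_q-g_p).$$
Iterating to level $m$ gives
$$E_f^*\le M\|E_f\|_{1,m}+M\sum_{k\le m}\ \sum_{J=[p,q]\in\mathcal D_k}w(J)\|g_q-g_p\|.\tag{17}$$

*One solution.* For $f=u$ we have $\|g_q-g_p\|\le Co_u(J)$. By (8), (14) and (17), $E_u^*\le C(Y_u+R\Lambda)$. Combine this with (16), taking $c_1$ small enough to absorb the term $\kappa E_u^*$. We get
$$E_u^*+Y_u\le CR\Lambda.\tag{18}$$
The same bound holds for $\bar u$. With $\bar u=u$ and $\varepsilon=1$, (15) and (18) prove (12) on $I$.

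*The difference.* For $f=v$, hypothesis (G) gives
$$\|g_q-g_p\|\le C\big(|v_q-v_p|+|v_p||\bar u_q-\bar u_p|\big)\le C\big(o_v(J)+\varepsilon\,o_{\bar u}(J)\big).$$
The difference of the two $\mathbb X_J$ terms in $\rho_u$ and $\rho_{\bar u}$ is
$$\mathbb X_J\big(DG(u_p);v_p,g_p\big)+\mathbb X_J\big(DG(u_p)-DG(\bar u_p);\bar u_p,G(\bar u_p)\big).$$
Consequently
$$|E_v|\le|\rho_u|+|\rho_{\bar u}|+C\big(w\,o_v+\varepsilon w\,o_{\bar u}+L_R\,\varepsilon w^2\big).$$
By (14) and (16)–(18),
$$E_v^*\le C\big(Y_v+\varepsilon Y_{\bar u}+L_R\,\varepsilon\Lambda\big)\le C\kappa E_v^*+CL_R\,\varepsilon\Lambda.$$
Absorb the first term and use (15). This proves (13) on $I$.

*General intervals.* The maximal dyadic subintervals $I_i=[s_i,t_i]$ of $[s,t]$ cover its interior, and there are at most two of each length. Hence $\sum_i|I_i|=h$ and $\sum_i|I_i|^\gamma\le Ch^\gamma$. By telescoping and continuity,
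$$f_t-S(h)f_s=\sum_iS(t-t_i)Z_f(I_i).$$
Summing the dyadic estimates proves the proposition. ∎

## 4. Proof of Theorem 1

### Step 1. Non-explosion and stability

**Lemma 9.** *Let $u,\bar u$ be pathwise solutions on $[a,b]\subset[-N,N]$.*

*(a) With a deterministic $c$, we have $\sup|u|\le C(K,N)(1+|u_a|)^{\exp(c(b-a))}$.*

*(b) If $2+|u|,\,2+|\bar u|\le R$, then $\sup|u-\bar u|\le C'|u_a-\bar u_a|^\alpha$. Here $C'$ and $\alpha\in(0,1)$ depend on the solutions only through $R$, and do not depend on $a,b$.*

*Proof.* Put $\lambda=\log(4M)$.

(a) Choose $h_0>0$ with $Kh_0^\gamma\le\min(c_1,1/(4C_1))$. Let
$$R_0=\max(2+|u_a|,e^{1/h_0}),\qquad R_j=(4M)^jR_0.$$
Let $\tau_0=a$. For $j\ge1$, let $\tau_j$ be the first time at which $2+|u|=R_j$, if there is one.

If $h=\tau_j-\tau_{j-1}\le h_0$, then (12) gives
$$R_j\le\tfrac14R_j+C_1R_jh\log R_j+\tfrac14R_j.$$
So $h\ge1/(2C_1\log R_j)$. By the choice of $R_0$, this also holds if $h>h_0$. Whenever $\tau_n$ exists, it follows that
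$$b-a\ge\sum_{j=1}^n\frac1{2C_1\log R_j}\ge\frac1{2C_1\lambda}\log\frac{\log R_{n+1}}{\log R_1}.$$
Taking the last such $n$ gives $2+|u|\le R_{n+1}\le R_1^{\exp(2C_1\lambda(b-a))}$.

(b) Let $v=u-\bar u$. Choose $h_1>0$ with $Kh_1^\gamma\le\min(c_1,1/(4C_1L_R))$, and put
$$\delta=\min(1/R,e^{-1/h_1}),\qquad \alpha=\exp(-8C_1L_R\lambda N).$$
Suppose $\varepsilon_0>0$, $|v_a|\le\varepsilon_0$ and $4M\varepsilon_0^\alpha\le\delta$. Put $\varepsilon_j=(4M)^j\varepsilon_0$. Let $\tau_0=a$, and let $\tau_j$ be the first time at which $|v|=\varepsilon_j$.

Suppose $\tau_n$ exists and $\varepsilon_n\le\delta$. For $j\le n$ we have $\log(R/\varepsilon_j)\le2\log(1/\varepsilon_j)$. The argument in (a), now using (13), gives
$$2N\ge\sum_{j=1}^n\frac1{4C_1L_R\log(1/\varepsilon_j)}\ge\frac1{4C_1L_R\lambda}\log\frac{\log(1/\varepsilon_0)}{\log(1/\varepsilon_n)}.$$
Thus $\varepsilon_n\le\varepsilon_0^\alpha$, and so $\varepsilon_{n+1}\le\delta$. Since $\varepsilon_1\le\delta$, induction shows that every level reached is at most $\varepsilon_0^\alpha$. Hence $\sup|v|\le4M\varepsilon_0^\alpha$.

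Take $\varepsilon_0=|v_a|$, or let $\varepsilon_0\downarrow0$ if $v_a=0$. In the remaining case $4M|v_a|^\alpha>\delta$, use $|v|\le2R$. ∎

In particular, pathwise solutions are unique. From now on, $C'$ and $\alpha$ may depend on $\omega,N,\gamma$ and a bound for the initial values. Lemma 9(a) and (12) give, for all $s<t$ in the domain of $u$,
$$|u_t-S(t-s)u_s|\le C'(t-s)^\gamma.\tag{19}$$

### Step 2. The flow

Extend each solution starting at $(s,x)$ by the constant $x$ before time $s$. Let $u,u'$ be pathwise solutions starting at $(s,x)$ and $(s',x')$, with $-N\le s\le s'\le N$. Use (19) up to time $s'$ and Lemma 9 afterwards. This gives
$$\sup_{[-N,N]}|u-u'|\le C'\Big(|x-x'|+\sup_{h\le s'-s}|S(h)x-x|+(s'-s)^\gamma\Big)^\alpha.\tag{20}$$

Fix a countable dense set $V_0\subset V$, and Borel versions of the Itô solutions starting at points of $\mathbb Q\times V_0$. By Lemma 5, they are all pathwise solutions on a Borel set $\Omega_1\subset\Omega_0$ of full measure.

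Given $(s,x)$, choose $(s_n,x_n)\in\mathbb Q\times V_0$ converging to it, with $s_n\le s$. For $\omega\in\Omega_1$, the corresponding solutions converge locally uniformly, by (20). The limit takes the value $x$ at time $s$, by (19). It is a pathwise solution on $[s,\infty)$, because $\rho_u(J)$ is continuous in $u$, so that (7) passes to the limit on all sufficiently short dyadic intervals.

Denote this solution by $\psi(s,t,\omega,x)$. It is continuous in $(s,t,x)$ by (20), and Borel in $\omega$. It is therefore jointly Borel. Uniqueness gives
$$\psi(s,t,\omega,x)=\psi\big(q,t,\omega,\psi(s,q,\omega,x)\big),\qquad s\le q\le t.\tag{21}$$
By Lemma 5 and uniqueness, $\psi(s,\cdot,\cdot,x)$ is indistinguishable from the Itô solution for every fixed $(s,x)$.

### Step 3. Properties of the flow

We verify (iii)–(v) from every initial time. Property (iii) is Lemma 9.

For (iv), take the initial time to be $0$ for ease of notation. Let $0<s<t$, $h=t-s$ and $s_j=\max(0,s-(2^j-1)h)$. Then
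$$u_s=S(s)x+\sum_{j\ge0}S(s-s_j)\big(u_{s_j}-S(s_j-s_{j+1})u_{s_{j+1}}\big).$$
Apply $S(h)-1$, and use analyticity and (19). We obtain
$$|u_t-u_s|\le C'\Big(\frac ht+\sum_{j\ge0}2^{-j}(2^jh)^\gamma\Big)\le C'(h/s)^\gamma.$$

By (19), the image of a ball under $\psi(s,t,\omega,\cdot)$ lies within $C'h^\gamma$ of the image of a bounded set under $S(h)$, for every $0<h<t-s$. If $S$ is compact, this image is therefore totally bounded. This proves (iv).

For (v), take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$. On $V\times V\times\mathbb R$, consider the equation with generator $A\oplus A\oplus0$ and coefficients
$$\tilde\Phi(x,z,\epsilon)=\Big(\Phi(x),\ \chi(|z|^2)\chi(\epsilon^2)\int_0^1D\Phi(x+r\epsilon z)z\,dr,\ 0\Big),\qquad\Phi\in\{F,G\}.$$
Under the hypotheses of (v), these satisfy (F) and (G). By Itô uniqueness and continuity, the resulting flow almost surely has the form $(\psi,\eta,\epsilon)$, with $\eta=0$ when $z=0$.

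Fix a bounded time interval and an open ball of values of $x$. By Lemma 9, there is $\delta>0$ such that $|\eta|\le1/2$ whenever $|z|<\delta$ and $|\epsilon|\le1$. The cutoffs then equal $1$. Apply local uniqueness of Itô solutions to a countable dense set of data, and extend by continuity. This gives
$$\psi(s,t,\omega,x+\epsilon z)-\psi(s,t,\omega,x)=\epsilon\,\eta(s,t,\omega,x,z,\epsilon)$$
for all these data, outside one null set, which we remove from $\Omega_1$.

By Lemma 9, $\eta$ is Hölder continuous in $(x,z,\epsilon)$ on this set. So the directional derivatives of $\psi$ exist, and they are bounded and continuous in $x$, uniformly over unit directions. This implies continuous Fréchet differentiability.

### Step 4. The perfect cocycle

The remaining argument is a standard perfection procedure; compare [AS]. Outside $\Omega_1$, put $\psi(s,t,\omega,x)=S(t-s)x$. Then continuity, (21) and the properties in Step 3 hold for every $\omega$.

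Let $\psi^a(\omega)$ be the function $(s,t,x)\mapsto\psi(s-a,t-a,\theta_a\omega,x)$. For fixed $a$, both $\psi^a$ and $\psi^0$ are continuous versions of the Itô solutions, so they agree almost surely. By Fubini's theorem, the set
$$\Omega_*=\{\omega:\ \psi^a(\omega)=\psi^b(\omega)\text{ for Lebesgue-almost all }(a,b)\}$$
has full measure. It is Borel, since equality can be tested on a countable dense set of $(s,t,x)$. It is invariant, because
$$\psi^a(\theta_q\omega)(s,t,x)=\psi^{a+q}(\omega)(s+q,t+q,x).$$

For $\omega\in\Omega_*$, let $\psi^*(\omega)$ be the almost-everywhere value of $a\mapsto\psi^a(\omega)$. It is measurable, being equal pointwise to $\int_0^1\psi^a(\omega)\,da$. It equals $\psi^0(\omega)$ almost surely, and
$$\psi^*(\theta_q\omega)(s,t,x)=\psi^*(\omega)(s+q,t+q,x).$$
Define $\varphi(t,\omega,x)=\psi^*(\omega)(0,t,x)$ on $\Omega_*$, and $\varphi(t,\omega,x)=S(t)x$ elsewhere. The last identity and (21) give (ii). The other assertions follow from Steps 2 and 3. ∎

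## 5. Proof of Theorem 2

In (a) and (b) we use a nonpositive self-adjoint $A$ with compact resolvent. Replacing $(A,F)$ by $(A-1,F+\mathrm{id})$ leaves the equation unchanged and gives the stated form.

### (a) Hurst index below 1/2

On $V=\ell^2\times\mathbb R$, with $0<\lambda_n\uparrow\infty$ to be chosen, consider
$$dx_n=-\lambda_nx_n\,dt+n^{-1}d\omega,\qquad dz=\Big(\sum_nn^{-1}x_n\Big)d\omega.$$
We may assume that all paths vanish at $0$. Put
$$\xi_\lambda(t)=\omega(t)-\lambda\int_0^te^{-\lambda(t-r)}\omega(r)\,dr.$$
This depends continuously on $\omega$ in the uniform norm. For $C^1$ paths and zero initial data, we have $x_n=\xi_{\lambda_n}/n$ and $\dot\omega=\dot\xi_\lambda+\lambda\xi_\lambda$. Hence
$$z(1)=\sum_nn^{-2}\Big(\tfrac12\xi_{\lambda_n}(1)^2+\lambda_n\int_0^1\xi_{\lambda_n}^2\,dt\Big).\tag{22}$$

For fractional Brownian motion, self-similarity gives
$$\lambda\int_0^1\xi_\lambda^2\,dt\ \overset{d}=\ \lambda^{1-2H}\cdot\frac1\lambda\int_0^\lambda\xi_1^2\,dt.$$
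The process $\xi_1$ differs by $O(e^{-t})$ from the stationary fractional Ornstein–Uhlenbeck process, which is ergodic and has positive variance [CKM]. Since $H<1/2$, the left side tends to infinity in probability.

Choose $\lambda_n$ with $\mathbb P(\lambda_n\int_0^1\xi_{\lambda_n}^2dt<n^2)\le2^{-n}$. By the Borel–Cantelli lemma, the series (22) diverges for almost every fractional Brownian path. Fatou's lemma then gives $z^j(1)\to\infty$ along every uniform approximation by $C^1$ paths. ∎

### (b) Regularity below $C^{1,1}$

Davie [Da] showed that pathwise uniqueness can fail for $C^{2-\epsilon}$ vector fields chosen to depend on the Brownian path. Here the vector field is deterministic, and the initial value makes the choice. We build a cascade in which a signal of size $\varepsilon_k$ produces one of the much larger size $\varepsilon_{k-1}$.

Write $W=(y,\beta)$, with $y$ a standard three-dimensional Brownian motion and $\beta$ an independent scalar one. Put $\delta=(1-\alpha)/4$, so that $\alpha+3\delta<1$. Starting from a small $\varepsilon_0>0$, define $\varepsilon_k$ by
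$$\varepsilon_{k-1}=\varepsilon_k^{\alpha+3\delta}.$$
This sequence decreases doubly exponentially.

*A probabilistic estimate.* Choose $\eta\in C_c^\infty((1,2))$ with $\int\eta^2=1$, and $\zeta\in C_c^\infty(\mathbb R^3)$ with $\sum_{m\in\mathbb Z^3}\zeta(\cdot-m)^2=1$. For $k\ge1$ put
$$N_{k,m}=\int_0^1\eta(2^kt)\,\zeta(y_t/\varepsilon_k-m)\,d\beta_t.$$
For fixed $k$, and conditionally on $y$, these are centred Gaussian variables. Their variances $v_m$ sum to $2^{-k}$, and each is correlated with boundedly many others. Moreover,
$$\mathbb E\sum_mv_m^2\le C\int_0^1\!\!\int_0^1\mathbb P(|y_t-y_s|\le C\varepsilon_k)\,ds\,dt\le C\int_0^1\min(1,\varepsilon_k^3r^{-3/2})\,dr\le C\varepsilon_k^2.$$
It follows that $\operatorname{Var}(\sum_mN_{k,m}^2)$ and $\mathbb E\sum_mN_{k,m}^4$ are at most $C\varepsilon_k^2$. Outside an event of probability at most $C(4^k\varepsilon_k^2+\varepsilon_k^{2\delta})$, we therefore have
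$$\sum_mN_{k,m}^2\ge2^{-k-1},\qquad\sum_mN_{k,m}^4\le\varepsilon_k^{2-2\delta}.$$
Hölder's inequality then gives
$$\sum_m|N_{k,m}|\ge\Big(\sum_mN_{k,m}^2\Big)^{3/2}\Big(\sum_mN_{k,m}^4\Big)^{-1/2}\ge8^{-k}\varepsilon_k^{\delta-1}.$$

Take $\varepsilon_0$ so small that the exceptional probabilities sum to at most $1/4$, and that $\varepsilon_k^\delta\le(8e)^{-k}$ for all $k\ge1$. Choose a ball that contains $y([0,1])$ with probability at least $3/4$. Let $\mathcal M_k$ be the finite set of $m$ for which the support of $\zeta(\cdot/\varepsilon_k-m)$ meets this ball. On an event $\mathcal E$ of probability at least $1/2$,
$$\sum_{m\in\mathcal M_k}|N_{k,m}|\ge e^k\varepsilon_k^{2\delta-1}\qquad\text{for all }k\ge1.\tag{23}$$

*The equation.* Let $\mathcal T_0$ be a single point, and let $\mathcal T_k=\mathcal T_{k-1}\times\{\pm1\}^{\mathcal M_k}$. Let $V_k$ be the Euclidean space with orthonormal basis $(e_\tau)_{\tau\in\mathcal T_k}$.

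Take a smooth $\chi$ equal to $0$ on $(-\infty,3/4]$ and to $1$ on $[1,\infty)$. On $V_k$ put $\chi_\tau(x)=\chi(x_\tau)\chi(x_\tau/|x|)$, with $\chi_\tau(0)=0$. These functions have disjoint supports, because $2(3/4)^2>1$. Their derivatives up to order two are bounded independently of $k$, and $\chi_\tau(re_\tau)=1$ for $r\ge1$.

Define $g_k:\mathbb R\times\mathbb R^3\times V_k\to V_{k-1}$ by
$$g_k(c,z,x)=\varepsilon_k^{1+\alpha+\delta}e^{-(k-1)c}\eta(2^kc)\sum_{\tau=(\tau',\sigma)\in\mathcal T_k}\chi_\tau(x/\varepsilon_k)\sum_{m\in\mathcal M_k}\sigma_m\zeta(z/\varepsilon_k-m)\,e_{\tau'}.$$
At each point only boundedly many terms are nonzero. Hence $\|D^jg_k\|_\infty\le C\varepsilon_k^{1+\alpha+\delta-j}$ for $j=0,1,2$. Interpolation gives $\|g_k\|_{C_b^{1,\alpha}}\le C\varepsilon_k^\delta$, which is summable in $k$.

On $V=\mathbb R\times\mathbb R^3\times\bigoplus_{k\ge0}V_k$, the system
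$$dc=dt,\qquad dz=dy,\qquad dx^{k-1}=-(k-1)x^{k-1}dt+g_k(c,z,x^k)\,d\beta\quad(k\ge1)$$
therefore has coefficients of the required kind.

*Discontinuity.* The solution starting at $0$ has $x^k\equiv0$ for all $k$. Now let $\tau=(\sigma_1,\dots,\sigma_n)\in\mathcal T_n$. Start with $x^n(0)=e^n\varepsilon_ne_\tau$ and all other coordinates zero. This initial value has norm at most $8^{-n}$.

Consider the part of $\mathcal E$ on which $\sigma_{k,m}N_{k,m}=|N_{k,m}|$ for all $k\le n$ and $m\in\mathcal M_k$. We claim that, almost surely on this event, for each $0\le k\le n$,
$$x^k(t)\in[\varepsilon_k,\infty)\,e_{(\sigma_1,\dots,\sigma_k)}\qquad\text{for }2^{-k}\le t\le1.$$
For $k=n$ this holds because the higher levels remain zero and $x^n(t)=e^{-nt}x^n(0)$.

Suppose it holds for some $k\ge1$. Itô integrals of continuous adapted integrands agree almost surely on any event where the integrands agree, as one sees from Riemann sums. So for $2^{-k+1}\le t\le1$,
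$$x^{k-1}(t)=e^{-(k-1)t}\varepsilon_k^{1+\alpha+\delta}\sum_{m\in\mathcal M_k}|N_{k,m}|\ e_{(\sigma_1,\dots,\sigma_{k-1})}.$$
By (23), the coefficient is at least $\varepsilon_k^{\alpha+3\delta}=\varepsilon_{k-1}$. This proves the claim.

Thus, for almost every $\omega\in\mathcal E$, a fixed countable set contains initial values arbitrarily close to $0$ for which $|x^0(1)|\ge\varepsilon_0$. Any version of the solution agrees almost surely with these countably many solutions. It is therefore discontinuous at $0$ with probability at least $1/2$. ∎

### (c) Without analyticity

Regard $\ell^2(\mathbb C)\times\ell^2(\mathbb C)$ as a real Hilbert space, and consider
$$dx_n=2\pi in\,x_n\,dt,\qquad dz_n=x_n\,dW\qquad(n\ge1).$$
The variables $N_n=\int_0^1e^{2\pi int}\,dW_t$ are independent and identically distributed complex Gaussians. The initial values $((\log n)^{-1/4}e_n,0)$, $n\ge2$, tend to $0$. The corresponding solutions satisfy $|z(1)|=(\log n)^{-1/4}|N_n|$. By the Borel–Cantelli lemma, this sequence is almost surely unbounded. Hence no version is continuous at $0$. ∎

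## References

[AS] L. Arnold, M. Scheutzow, *Perfect cocycles through stochastic differential equations*, Probab. Theory Related Fields 101 (1995).

[CGGS] Y. Chen, H. Gao, M. J. Garrido-Atienza, B. Schmalfuß, *Pathwise solutions of SPDEs driven by Hölder-continuous integrators with exponent larger than 1/2 and random dynamical systems*, Discrete Contin. Dyn. Syst. 34 (2014).

[CKM] P. Cheridito, H. Kawaguchi, M. Maejima, *Fractional Ornstein–Uhlenbeck processes*, Electron. J. Probab. 8 (2003).

[Da] A. M. Davie, *Differential equations driven by rough paths: an approach via discrete approximation*, Appl. Math. Res. Express (2008).

[DZ] G. Da Prato, J. Zabczyk, *Stochastic Equations in Infinite Dimensions*, 2nd ed., Cambridge University Press, 2014.

[EW] S. Esquivel, H. Weber, *A stochastic flow for the stochastic Allen–Cahn equation with multiplicative noise*, arXiv:2608.23540.

[FS] P. Friz, B. Seeger, *Besov rough path analysis*, arXiv:2105.05978.

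[GH] A. Gerasimovičs, M. Hairer, *Hörmander's theorem for semilinear SPDEs*, Electron. J. Probab. 24 (2019).

[GHN] A. Gerasimovičs, A. Hocquet, T. Nilssen, *Non-autonomous rough semilinear PDEs and the multiplicative sewing lemma*, J. Funct. Anal. 281 (2021).

[GLS] M. J. Garrido-Atienza, K. Lu, B. Schmalfuß, *Random dynamical systems for stochastic evolution equations driven by multiplicative fractional Brownian noise with Hurst parameters $H\in(1/3,1/2]$*, arXiv:1502.05070.

[GP] B. Goldys, S. Peszat, *On linear stochastic flows*, arXiv:2105.04140.

[GT] M. Gubinelli, S. Tindel, *Rough evolution equations*, Ann. Probab. 38 (2010).

[HN1] R. Hesse, A. Neamţu, *Global solutions and random dynamical systems for rough evolution equations*, arXiv:1811.09517.

[HN2] R. Hesse, A. Neamţu, *Global solutions for semilinear rough partial differential equations*, Stoch. Dyn. 22 (2022).

[MZZ] S.-E. A. Mohammed, T. Zhang, H. Zhao, *The stable manifold theorem for semilinear stochastic evolution equations and stochastic partial differential equations*, Mem. Amer. Math. Soc. 196 (2008).

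[VF] M. Vaskouski, M. Firsau, *Existence and uniqueness of mild solutions to rough stochastic partial differential equations driven by fractional Brownian motion with Hurst index $H>1/4$*, arXiv:2611.26580.
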